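# Intrinsic volumes of manifolds with sectional curvature bounded below

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Riemannian manifolds with a lower bound on sectional curvature, with no assumption on volume. We prove that their Lipschitz–Killing curvatures are uniformly bounded as functionals on Lipschitz functions. In particular, all intrinsic volumes of a closed manifold are bounded in terms of its dimension, diameter and lower curvature bound, as conjectured by Alesker and Petrunin.

**Contents.** 1. Introduction. 2. Preliminaries. 3. A class of almost fibred manifolds. 4. Boundedness results I: the extreme cases. 5. Thin tubes. 6. Boxes. 7. Boundedness results II: the general case. 8. Intrinsic volumes.

## 1. Introduction

Our purpose is to extend to Riemannian manifolds an elementary property of convex bodies: their intrinsic volumes are bounded in terms of the diameter.

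For convex bodies this follows from monotonicity. For a closed Riemannian $n$-manifold, the intrinsic volumes were defined by Weyl [W]. They have the form
$$V_k(M)=\int_M\lambda_k\,d\mathrm{vol},\qquad k=0,\dots,n.$$
The *Lipschitz–Killing curvature* $\lambda_k$ is a polynomial of degree $(n-k)/2$ in the curvature tensor, and it vanishes when $n-k$ is odd. Here $V_n$ is the volume, $V_0$ is the Euler characteristic, and $V_{n-2}$ is a multiple of the total scalar curvature.

Assume that $\sec\ge-1$ and $\operatorname{diam}M\le D$. Then $V_n$ is bounded by Bishop's inequality, and $V_0$ by Gromov's theorem on Betti numbers [Gr]. The third known case is due to Petrunin [P].

**Theorem 1.1 (Petrunin).** *On a complete $n$-manifold with $\sec\ge-1$, the integral of the scalar curvature over a unit ball is at most $C(n)$.*

In a joint project with Petrunin, Alesker conjectured that every $V_k$ is bounded [A1, Conjecture 3.1]. He also formulated conjectures on the limits of $V_k$, which were studied for $k=n-2$ without collapse in [LP], for $k=0$ in [F], and for Riemannian submersions in [A2]. Recent developments of Theorem 1.1 are in [Li] and [GLL].

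To our knowledge, boundedness was open for all $0<k<n-2$ with $n-k$ even. One difficulty is that the higher $\lambda_k$ have no sign, even when $\sec>0$ [Ge]. We prove the conjecture in Section 8, in the following local form. Put $\|\psi\|=\sup|\psi|+\operatorname{Lip}\psi$.

**Theorem 1.2.** *Let $M$ be a complete Riemannian $n$-manifold with $\sec\ge-1$. For every $k$ and every Lipschitz function $\psi$ supported in a unit ball,*
$$\Big|\int_M\psi\,\lambda_k\,d\mathrm{vol}\Big|\le C(n)\|\psi\|.$$

**Theorem 1.3.** *If $M$ is a closed connected $n$-manifold with $\sec\ge-1$ and diameter at most $D$, then $|V_k(M)|\le C(n,D)$ for all $k$. If a sequence of such manifolds converges to an Alexandrov space of dimension less than $k$, then $V_k\to0$ along it.*

The second assertion is one of the predictions of [A1]. We do not prove the general limit formula proposed there, nor an $L^1$ bound for $\lambda_k$.

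The idea of the proof is as follows. It is enough to treat the Euler form. As in [Gr] and [P], we use an induction on the dimension of the fibres of an almost Riemannian submersion onto $\mathbb R^m$. We cut the manifold into boxes with fibres of size $s$ and horizontal sides $a_1,\dots,a_m\le\sqrt s$. After an anisotropic change of metric, the inductive hypothesis shows that a box contributes at most a multiple of $\prod_j s/a_j$.

The boxes are chosen by optimal transport, so that the total contribution at scale $s$ is at most $s^{-1/4}$. This is not summable over the scales. However, the Euler form can be replaced, one box at a time, by the product of a form on the base and the Euler form of the fibres. Each replacement preserves the total integral, and $\psi$ oscillates by at most $\sqrt s$ on a box. The resulting series converges.

Several tools come from earlier work. The calculus of semiconcave functions follows Perelman [Pe], and the Gaussian description of Euler forms follows [AT] and [N]. The use of Brenier's map in §4.1 is that of Serre [S]. The regularization in §2.3 is the log-Laplace transform, as in [BE]. The counting in Lemma 3.4(iii) is that of the perceptron algorithm.

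## 2. Preliminaries

We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ for the two-sided inequality. Constants depend only on the dimension and on quantities fixed earlier. *Scales* are powers of $2$. When a small scale $t$ is given, $A\lessapprox B$ means $A\le C(\log\frac1t)^CB$.

For symmetric forms we put
$$(A\wedge B)(X,Y)=\tfrac12\big(A(X,X)B(Y,Y)+A(Y,Y)B(X,X)\big)-A(X,Y)B(X,Y).$$
We regard curvature in the same way, so that $R=\sec\cdot\, G\wedge G$. If $\pm A\le A'$ and $\pm B\le B'$, then $|A\wedge B|\lesssim A'\wedge B'$. Top-degree forms are treated as densities.

### 2.1. Comparison

Let $\sec\ge-1$ and $\rho=d^2/2$. Let $\log_xq$ be the initial vector of any minimal geodesic from $x$ to $q$. For points $q_i$ with weights $\beta_i$ of sum $1$, put
$$\kappa_x(q,q')=|\log_xq-\log_xq'|^2-d^2(q,q'),$$
$$\Phi(x,\beta)=\sum\beta_i\rho(x,q_i)-\tfrac12\sum\beta_i\beta_j\rho(q_i,q_j).$$
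Suppose all points lie within a bounded distance $a$ of $x$. Let $q_\tau$ be the point at fraction $\tau$ of $[xq]$. Toponogov's theorem gives
$$\kappa_x\ge-Ca^4,\qquad \kappa_x(q_\tau,q'_\tau)\le\tau^2\kappa_x(q,q')+Ca^4.\tag{2.1}$$
For $\beta\ge0$ we have (compare [LS])
$$\begin{aligned}2\Phi(x,\beta)&=\Big|\sum\beta_i\log_xq_i\Big|^2+\tfrac12\sum\beta_i\beta_j\kappa_x(q_i,q_j),\\ 2\min\Phi(\cdot,\beta)&\le\tfrac12\sum\beta_i\beta_j\kappa_x(q_i,q_j)+Ca^4.\end{aligned}\tag{2.2}$$
The first line is an identity. For the second, evaluate $\Phi$ at $\exp_x\sum\beta_i\log_xq_i$.

A minimum point $\bar q$ of $\Phi(\cdot,\beta)$ is a *barycentre*. There $\sum\beta_i\log_{\bar q} q_i=0$. Hence $\operatorname{Hess}F\le Ag$ implies Jensen's inequality
$$F(\bar q)\ge\sum\beta_iF(q_i)-A\sum\beta_i\rho(\bar q,q_i).$$

On compact sets, semiconcave functions can be approximated uniformly by smooth ones with almost the same upper Hessian bound [GW]. The differentials of the approximations are close to supergradients at nearby points. So bilinear inequalities valid for all supergradients pass to them, with arbitrarily small errors.

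### 2.2. Euler measures

Let $Z$ be a centred Gaussian function with $\mathbb E(dZ\otimes dZ)=G$, for instance a random height function of a local isometric embedding. Then $\operatorname{Hess}Z$ is independent of $dZ$, and $\mathbb E(\operatorname{Hess}Z\wedge\operatorname{Hess}Z)=R$. In coordinates $(x,\xi)$ on $T^*M$, put
$$U_G=\mathbb E\Big[\delta_0(\xi+\partial Z)\bigwedge_id(\xi_i+\partial_iZ)\Big].$$
This is the Mathai–Quillen Thom form ([MQ], [N]). It equals $(\det G_{ij})^{-1/2}e^{-|\xi|^2/2}$ times a universal polynomial in $\nabla\xi$ and $R_{ijkl}$, and it is closed. A deformation of $G$ changes it by the differential of a form with Gaussian decay, supported where $G$ changes.

The *Euler measure* of a function $u$ is
$$\mathfrak e_G(u)=(du)^*U_G=\mathbb E\big[\delta_0(d(u+Z))\det\operatorname{Hess}(u+Z)\big].$$
For $F=(F_1,\dots,F_N)$ and a standard Gaussian vector $\xi$,
$$\mathfrak e_{G+\sum dF_i^2}(u)=\mathbb E\,\mathfrak e_G(u+\xi\cdot F).\tag{2.3}$$

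Now add $\sum Q_{ij}\,dF_i\otimes dF_j$ to the Hessian in the definition. The result has the form
$$\mathfrak e_G(u;Q)=\sum\det Q_{IJ}\,\mathfrak e_G^{IJ}(u).$$
We call the $\mathfrak e^{IJ}_G$ the *minor measures* of $F$. If $U_G$ is pulled back by $(x,\pi)\mapsto du-\pi\cdot dF$ and multiplied by $dF_J$, the coefficient of $d\pi_I$ is $\pm\mathfrak e_G^{IJ}(u-\pi\cdot F)$.

### 2.3. Regularization of convex functions

Let $w$ be a $C$-Lipschitz function on the unit ball of $\mathbb R^m$, with $w-|z|^2$ convex, and let $w^*$ be its Legendre transform. Put
$$\Delta w(z,X)=w(z+X)+w(z-X)-2w(z),$$
$$w_s(z)=s\log\int_{|\lambda|\le2C}e^{(\lambda\cdot z-w^*(\lambda))/s}\,d\lambda,\qquad|X|^2_{z,s}=s^{-1}D^2w_s(z)(X,X).$$
Let $\Pi(z,s)=\{|X|_{z,s}\le c\}$, where $c$ is a small constant.

**Lemma 2.1.** *For $|z|\le1$ and $s\le s'\le1$:*

*(i) $|w_s-w|\lesssim s\log\frac2s$, $\ |\nabla w_s|\lesssim1$, and $|X|_{z,s}\lesssim|X|/s$.*

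*(ii) The norms $|\cdot|_{z',s}$, for $z'\in z+\Pi(z,s)$, agree up to a factor $2$.*

*(iii) $|X|_{z,s'}\lesssim|X|_{z,s}\lesssim(s'/s)|X|_{z,s'}$.*

*In particular, for $|z|\le\frac12$ and small $s$, we have $|X|^2\lesssim\Delta w(z,X)\lesssim s\log\frac1s$ on $\Pi(z,s)$.*

*Proof.* The exponent $\lambda\cdot z-w^*(\lambda)$ is Lipschitz in $\lambda$ and has maximum $w(z)$. The number $|X|_{z,s}$ is the standard deviation of $\lambda\cdot X/s$ under a log-concave probability measure. These facts give (i).

Third central moments of log-concave measures are bounded by the cube of the standard deviation, which gives (ii). The standard deviation of $\lambda\cdot X$ is comparable to the width, in the direction $X$, of the set where the exponent is within $s$ of its maximum. Concavity then gives (iii). ∎

Fix a small scale $t$. Let $W=A|z|^2+\sum_{t\le s\le1}w_s$, where $A$ is a large multiple of $\log\frac1t$. Put
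$$B(z',z)=W(z')-W(z)-\nabla W(z)\cdot(z'-z),\qquad d_W(z,z')=t+B(z,z')+B(z',z).$$

**Lemma 2.2.** *For $|z|\le\frac12$ and $t\le H\le c$, there is a symmetric convex set $U$ such that*
$$\{B(\cdot,z)\le H\}\subset z+\tfrac1{100m}U,\qquad \Delta W(z,X),\ \Delta w(z,X)\lessapprox H\ \text{ on } U.$$
*Consequently, there is $P\lessapprox1$ such that, on $\{|z|\le\frac12\}$,*
$$d_W(z,z')\le P\big(t+B(z',z)\big),\qquad d_W(z,z'')\le P\max\{d_W(z,z'),d_W(z',z'')\}.$$

*Proof.* Take a scale $s_0$ equal to a large multiple of $H$. Let $U$ consist of the vectors that belong to $\Pi(z,s)$ for all $s\ge s_0$ and satisfy
$$A|X|^2+\sum_{s\ge s_0}D^2w_s(z)(X,X)\le CH.$$
By Lemma 2.1(ii), the inclusion holds, and the terms of $W$ with $s\ge s_0$ have total second difference $\lesssim H$. The other terms, and $w$, differ from $w_{s_0}$ by $\lessapprox H$.

Convexity now gives
$$d_W(z',z'')-t\lessapprox H\|z'-z''\|_U\quad\text{on } z+U/2.\tag{2.4}$$
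This implies the last two inequalities. For $H>c$ they are trivial. ∎

## 3. A class of almost fibred manifolds

### 3.1. Tame functions and structures

We write $[F]\le A$ if $|dF|\le A$ and $\pm\operatorname{Hess}F\le\operatorname{Hess}F^\sharp+AG$, for some smooth $F^\sharp$ with $|dF^\sharp|\le A$. A function is *tame* if $[F]\lesssim1$. Lipschitz semiconcave smooth functions are tame, and so are smooth functions of bounded tame functions.

**Definition 3.1.** Let $(M,G,o)$ be a pointed $n$-manifold whose closed ball of radius $1/\delta$ about $o$ is compact. An *$(m,k,\delta)$-structure* consists of the following data on this ball.

(a) A smooth function $v$ with $|dv|\le\delta$, such that $\omega:=\operatorname{Hess}v+\delta G\ge0$ and $R\ge-\omega\wedge\omega$.

(b) A smooth map $y$ to $\mathbb R^m$ with $\pm\operatorname{Hess}y_i\le\omega$ and $|\langle dy_i,dy_j\rangle-\delta_{ij}|\le\delta$.

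(c) Locally semiconcave functions $f_1,\dots,f_k$ with $\operatorname{Hess}f_j\le\omega$, and $\big||df_j|-1\big|\le\delta$ wherever $df_j$ exists. All their supergradients $\xi_j$ satisfy
$$|\langle\xi_j,dy_i\rangle|\le\delta,\qquad\langle\xi_i,\xi_j\rangle\le a_{ij}\quad(i\ne j),$$
where the $a_{ij}$ are constants with $\sum_{i\ne j}a_{ij}\le2k+\delta$.

To *magnify* means to multiply all lengths and functions by a large constant. This preserves structures and does not increase $[F]$. We normalize $v(o)=0$ and $y(o)=0$. The letter $\varepsilon$ denotes varying quantities that tend to $0$ with $\delta$.

**Lemma 3.2.** *Let $F=(F_1,\dots,F_N)$ be tame, and let $G'=e^{2\phi(F)}G+F^*\tau$. Suppose that the $C^2$ norms of the function $\phi$ and of the tensor $\tau$, as well as $[y'-y]$, are at most $\epsilon_1$. Then $(G',y',f)$ has an $(m,k,\delta')$-structure, where $\delta'\to0$ as $\delta,\epsilon_1\to0$. Moreover $[u]_{G'}\lesssim[u]_G$.*

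*Proof.* Let $\theta=\sum\operatorname{Hess}F_i^\sharp+CG$. Apply the Gauss equation to the graph of $F$, and then the formula for a conformal change. This gives
$$\operatorname{Hess}'u-\operatorname{Hess}u=O(\epsilon_1|du|)\,\theta,\qquad R'-e^{2\phi}R=O(\epsilon_1)\,\theta\wedge\theta.$$
Take $v'=C\big(v+\sqrt{\epsilon_1}\sum F_i^\sharp+\sum(y_i'-y_i)^\sharp\big)$. ∎

**Lemma 3.3.** *On balls of bounded radius the following hold.*

*(i) The metric $g=e^{-2v}(G+2dv^2)$ has $\sec\ge-\varepsilon$, and $\operatorname{Hess}^gF-\operatorname{Hess}^GF=O(\delta|dF|)(\omega+G)$.*

*(ii) Each fibre of $y$ has a $(0,0,\varepsilon)$-structure.*

*(iii) Along a minimal unit-speed geodesic joining two points of a fibre, $|y'|\le\varepsilon$. The intrinsic distance of the fibre is at most $1+\varepsilon$ times the ambient one.*

*Proof.* The metric $G_1=G+2dv^2$ has curvature
$$R+\frac{2\operatorname{Hess}v\wedge\operatorname{Hess}v}{1+2|dv|^2}\ge-4\delta\,\omega\wedge G.$$
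The conformal change adds at least $\omega\wedge G_1-C\delta\,G_1\wedge G_1$. This gives (i). Part (ii) is the Gauss equation.

Along a geodesic, $|y''|\lesssim v''+C\delta$. So $y'$ has total variation at most $\varepsilon$. It follows that the distance to a point of the fibre can always be decreased along the fibre at rate $1-\varepsilon$. This gives (iii). ∎

From now on, distances and logarithms refer to $g$. Curves in $\mathbb R^m$ have horizontal lifts of almost the same length.

### 3.2. Improving a structure

**Lemma 3.4.** *Given $\delta'$, the following hold for small $\delta$, after a magnification depending on $\delta'$.*

*(i) Suppose a point $x'$ in the fibre of $o$ satisfies $\frac12\le d(o,x')\le2$ and*
$$\sum f_j(x')\ge\sum f_j(o)-\tfrac34d(o,x').$$
*Then there is an $(m,k+1,\delta')$-structure with the same $y$.*

*(ii) Suppose the unit ball of that fibre carries a smooth function $f$ with $|df|$ sufficiently close to $1$. Then $y$ extends to an $(m+1,0,\delta')$-structure. If $m=0$ and $\operatorname{Hess}f\le\omega$, we can take $y_1=f$.*

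*(iii) The hypothesis of (ii) holds if $k=K(n,\delta')$ is large enough.*

*Proof.* (i) Put $f_{k+1}=d(x',\cdot)$. By Lemma 3.3(iii), its supergradients near $o$ are almost tangent to the fibres. Semiconcavity along geodesics to $x'$ allows us to take
$$a_{j,k+1}=\frac{f_j(o)-f_j(x')}{d(o,x')}+\text{a small error}.$$
The sum of the $a_{ij}$ then increases by less than $2$.

(ii) Follow the gradient line of $f$ in both directions, to points $x^\pm$. By Lemma 3.3(iii), $o$ is almost their midpoint. The smoothed distances $d_\pm$ to these points are semiconcave, and $d(d_++d_-)$ is small near $o$. Take $y_{m+1}=d_-$ and add a multiple of $-(d_++d_-)$ to $v$. In the last case, $f$ can replace $d_-$.

(iii) Put $a_{ii}=(1+\delta)^2$. The numbers $a_{ij}-\langle\xi_i,\xi_j\rangle$ are nonnegative. Their sum is at most $4k$, because $|\sum\xi_j|^2\ge0$.

Fix a point where all $f_j$ are differentiable. There is a set $I$ of at least $c(\epsilon_1)k$ indices whose differentials at that point are $\epsilon_1$-close. Thus $a_{ij}\ge1-C\epsilon_1$ on $I$. Every supergradient of $|I|^{-1}\sum_If_j$, at every point, therefore has squared length at least $1-C\epsilon_1-4k/|I|^2$. Smooth this function and restrict it to the fibre. ∎

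### 3.3. The main estimate

**Theorem 3.5.** *For all $n,m,k$ there are $\delta,C>0$ with the following property. For every $(m,k,\delta)$-structure, every smooth $u$, every $p\in\mathbb R^m$ and every $\psi$ supported in $B(o,1)$,*
$$\Big|\int\psi\,\mathfrak e_G(u+p\cdot y)\Big|\le C\|\psi\|\,e^{C[u]-|p|}.\tag{3.1}$$

**Lemma 3.6.** *If (3.1) holds for $n,m,k$, then it also holds, with a smaller $\delta$, for the minor measures of any tame $F$. The constant in the exponent does not depend on $F$.*

*Proof.* Normalize $F(o)=0$. By Lemma 3.2, (3.1) applies to $G_1=G-\epsilon_1^2\sum dF_i^2$ for small $\epsilon_1$. Let $\Gamma$ be the Gaussian density of variance $\epsilon_1^2$. For symmetric $Q$, substitute $\xi+QF(x)$ for the Gaussian variable in (2.3). We obtain
$$\mathfrak e_G(u;Q)=\int\Gamma(\xi+QF)\,\mathfrak e_{G_1}\big(u+\xi\cdot F+\tfrac12Q(F,F)\big)\,d\xi.$$
This bounds $\mathfrak e_G(u;Q)$.

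It remains to recover the minor measures. The coefficients of $\det(H+dF^TQ\,dF)$ are, up to the factor $\det H$, the minors of the symmetric matrix $dF\,H^{-1}dF^T$. So they lie in the span of the arrays of minors of symmetric matrices. They are therefore fixed linear combinations of its values at finitely many symmetric $Q$. ∎

### 3.4. Setting of the induction

We prove Theorem 3.5 by induction on $n-m$. For fixed $n-m>0$ we treat $m=0$ first. For fixed $n$ and $m$ we use downward induction on $k$, starting from Lemma 3.4(iii).

We may thus assume the theorem and Lemma 3.6, with some $\delta'$, for $(n,m,k+1)$ and $(n,m+1,0)$. When $m>0$, we may also assume it for $(n-m,0,0)$. By a partition of unity, we may suppose that $\psi$ is supported in $B(o,c_0)$, where $c_0$ is a small constant.

Choose a scale $s_*$ at which the fibres are so close to Euclidean that Lemma 3.4(ii) applies. This scale depends on the manifold, but none of our constants will depend on it. Smooth $\sum f_j$ with an error much smaller than $s_*$, subtract $\delta^{-1/2}v$, and call the result $h$. Then
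$$\operatorname{Hess}h\le\varepsilon g,\qquad\pm\operatorname{Hess}y_i\le\varepsilon(g-\operatorname{Hess}h),\qquad|\langle dh,dy_i\rangle|\le\varepsilon.\tag{3.2}$$

We work in a ball of large fixed radius. A point $x$ is *$s$-improvable* if its fibre contains a point $x'$ with
$$d(x,x')\ge s,\qquad h(x')\ge h(x)-\tfrac12d(x,x').$$
We can move $x'$ towards $x$ along a geodesic and lift it back to the fibre. This makes $d(x,x')$ as small as we wish, and changes $\frac12$ by at most $\varepsilon$. So Lemma 3.4(i) applies at $x$ at scale $s$.

If all points of $B(o,c_0)$ are $c_0$-improvable, we are done. Otherwise, horizontal lifting to the fibre of a non-improvable point gives
$$h(x)\le h(o)-\tfrac12d(o,x)+C(c_0+|y(x)|).$$
Hence, for bounded $z$, the function $h$ attains its maximum $\mu(z)$ on the fibre over $z$ at an interior point $\sigma(z)$. The function $\mu$ is $\varepsilon$-Lipschitz.

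Define the *depth* $D=\mu\circ y-h$. For $s\ge s_*$, put
$$S_s=\big\{|z|\le\tfrac18:\ d(x,\sigma(z))\le2D(x)+s\ \text{ whenever } y(x)=z\big\},$$
and put $S_s=\emptyset$ for $s<s_*$. On $B(o,c_0)$ we have $D\lesssim c_0$ and $y\in S_{Cc_0}$. Horizontal lifting gives
$$d(x,\sigma(z_0))\lesssim D(x)+|y(x)-z_0|+s\qquad(z_0\in S_s).\tag{3.3}$$
Finally, for $s\ge s_*$ and $|y(x)|\le\frac18$,
$$D(x)\ge s\ \text{ or }\ y(x)\notin S_s\quad\Longrightarrow\quad x\text{ is }cs\text{-improvable}.\tag{3.4}$$
Indeed, if $d(x,\sigma(y(x)))\ge cs$, take $x'=\sigma(y(x))$. Otherwise take for $x'$ a point that violates the definition of $S_s$.

## 4. Boundedness results I: the extreme cases

### 4.1. The case $m=n$

By Lemma 3.3(iii), $y$ is a chart. Its Christoffel symbols are $-\operatorname{Hess}y_i$. So there is a Lipschitz convex function of $y$ whose Euclidean Hessian $\theta$ satisfies
$$\omega\le\theta,\qquad\pm\operatorname{Hess}(u+p\cdot y)\le N\theta,\qquad N=C(1+[u]+|p|).$$
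Let $R_0$ be the part of $R$ that is linear in the second derivatives of $G$. Then $S=R_0+C\theta\wedge\theta\ge|R|$.

Write the absolute value of the density of $\mathfrak e_G(u+p\cdot y)$ as $N^ne^{-|du+p\cdot dy|^2/2}f$. For every positive definite matrix $A$, a computation in an $A$-orthonormal frame gives
$$f\lesssim X^n\det A,\qquad X=\operatorname{tr}_A\theta+(\operatorname{tr}_AS)^{1/2}.$$

Let $A=D^2w$, where $w$ is smooth, convex and $C$-Lipschitz. Mixed determinants of Hessians of such functions have bounded integrals. The quantity $\operatorname{tr}_AR_0\,\det A$ is the mixed determinant of $R_0$ and $n-2$ copies of $A$. Multiply it by a cut-off and integrate by parts twice. Both derivatives fall on the cut-off, because the minors of a Hessian are divergence free. So this integral is bounded too.

By the Cauchy–Schwarz inequality, $\int X\det A\lesssim1$. Hence
$$\int f^{1/n}(\det D^2w)^{1-1/n}\lesssim1.$$
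By Brenier's theorem [B], there is a Lipschitz convex $w$ with $\det D^2w=f/\int f$ almost everywhere on the ball. Mollify it and use the concavity of $\det^{1/n}$. We get $\int f\lesssim1$, which implies (3.1).

### 4.2. The case $m=0<n$

There is a single fibre. Let $H$ be the least scale with $S_H\ne\emptyset$, and let $\sigma$ be the maximum point of $h$. The set where $\max(D,H)\approx s$ has diameter $\lesssim s$. Its points are $cs$-improvable, unless $s\approx s_*$.

By Lemma 3.4 and the inductive hypothesis, every $\psi'$ supported in this set satisfies
$$\Big|\int\psi'\,\mathfrak e_G(u+\pi h)\Big|\lesssim(\sup|\psi'|+s\operatorname{Lip}\psi')\,e^{C[u]+C|\pi|}.\tag{4.1}$$
The same holds for the minor measures of $h/s$.

Let $\chi$ be a cut-off equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\chi_s=\chi(D/s)$. Choose $s_0\approx c_0$ with $s_0\ge4H$ and $\chi_{s_0}=1$ on $\operatorname{supp}\psi$.

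Decompose $(\psi-\psi(\sigma))\chi_{s_0}$ dyadically. The piece at scale $s$ has norm $\lesssim s\|\psi\|$ in (4.1), so these pieces can be summed. Estimate (4.1) also applies to $\chi_{2H}$. It remains to bound $I(0)$, where
$$I(\pi)=\int(\chi_{s_0}-\chi_{2H})\,\mathfrak e_G(u+\pi h).$$
By Stokes' theorem, $I'$ is the sum of two integrals of minor measures, at the scales $s_0$ and $H$. So $|I'(\pi)|\lesssim e^{C[u]+C|\pi|}$.

Where $D\ge H$, semiconcavity along a geodesic to $\sigma$ gives $|dh|\ge\frac14$. Consider $G_\Lambda=G+\Lambda^2dh^2$ on this set, with $\Lambda$ large. Put $A=\varepsilon G-\operatorname{Hess}h$, which dominates a large multiple of $\omega$. By the Gauss equation, the curvature of $G_\Lambda$ is at least $-C\varepsilon A\wedge G$. Thus $G_\Lambda$ has a $(0,0,\varepsilon)$-structure, with $v$ a small multiple of $-h$.

In this metric $|d(\Lambda h)|=1+O(\Lambda^{-2})$. By Lemma 3.4(ii), $\Lambda h$ is therefore the coordinate of a $(1,0,\delta')$-structure.

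Define $\bar I$ like $I$, with $G_\Lambda$ in place of $G$. The inductive hypothesis gives $|\bar I'(\pi)|\lesssim e^{C[u]-|\pi|/\Lambda}$. Also $\bar I(+\infty)=0$, because $dh\neq0$ on the support of the integrand. So $|\bar I(0)|\lesssim e^{C[u]}$.

By (2.3), $\bar I(0)=\mathbb E\,I(\Lambda\xi)$. The bound on $I'$ now gives $|I(0)|\lesssim e^{C[u]}$, as required.

## 5. Thin tubes

From now on $0<m<n$.

### 5.1. Approximate linearity

Consider the functions
$$0,\qquad f_j-Cv,\qquad-v/\delta,\qquad\frac{\pm u-u^\sharp}{1+[u]}-Cv.\tag{5.1}$$
Each of them satisfies $|dF|\le C$ and $\operatorname{Hess}^gF\le Cg$. For a small constant $c$, let $\mu_F(z)$ be the maximum of $h+cF$ over the fibre. Let $w_0$ be $|z|^2$ plus the sum of the convex envelopes of the functions $C|z|^2-\mu_F$, taken on the ball of radius $2$.

**Lemma 5.1.** *If $z_0\in S_s$, then at each point $z$ these envelopes differ from the functions themselves by $O(|z-z_0|^2+s^2)$.*

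*Proof.* Let $z=\sum\beta_iz_i$, and let $q_i$ be maximizers over $z_i$. We have $D(q_i)\le Cc\,d(q_i,\sigma(z_i))$. So (3.3) gives $d(q_i,\sigma(z_0))\lesssim|z_i-z_0|+s$.

Let $\bar q$ be a barycentre. By (3.2), $|y(\bar q)-z|$ is at most $\varepsilon$ times the Jensen gap of $h$, up to squared distances. So that gap absorbs the cost of lifting $\bar q$ to the fibre over $z$. Therefore
$$\mu_F(z)\ge\sum\beta_i\mu_F(z_i)-C\sum\beta_i|z_i-z|^2-C(|z-z_0|^2+s^2).\qquad∎$$

In particular, there is a vector $\lambda$ with $|\lambda|\le\varepsilon+Cs$ such that
$$\ell:=\mu(z_0)+\lambda\cdot(y-z_0)-h\ \ge\ D-C|y-z_0|^2-Cs^2.$$
An ellipsoid $E$ centred at $0$ is *adapted* to $(z_0,s)$ if $(\operatorname{diam}E)^2\lesssim s$ and $\ell\le D+Cs$ over $z_0+E$. By Lemma 5.1, this holds when $\Delta w_0(z_0,\cdot)\lesssim s$ on $E$. Adding a ball of radius $Cs$ preserves it.

The *tube* is the set of points over $z_0+E$ with $D\lesssim s$. In the next lemma, all points are taken over a fixed small multiple of $E$. Our ellipsoids will always leave room for this.

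**Lemma 5.2.** *Let $E$ be adapted to $(z_0,s)$.*

*(i) $d(x,\sigma(y(x)))\lesssim D(x)+s$.*

*(ii) Let $x$ and $q_i$ lie in the tube. If the real numbers $\beta_i$ satisfy $\sum|\beta_i|\lesssim1$ and $|\sum\beta_i(y(q_i)-y(x))|\lesssim s$, then*
$$\Big|\sum\beta_i\log_xq_i\Big|\lesssim s.$$
*If the $\beta_i$ are convex weights, then also $\Phi(x,\beta)\le\min\Phi(\cdot,\beta)+Cs^2$.*

*(iii) For $x,q$ in the tube,*
$$|d\ell(\log_xq)|\lesssim s,\qquad|dy(\log_xq)-y(q)+y(x)|\le\varepsilon s.$$
*If $F$ is one of the functions (5.1), and $F-\lambda_F\cdot y$ oscillates by $O(s)$ on the tube with $|\lambda_F|\lesssim1$, then $|d(F-\lambda_F\cdot y)(\log_xq)|\lesssim s$.*

*Proof.* We have $\pm\operatorname{Hess}y_i\le\varepsilon(\operatorname{Hess}\ell+2g)$. Consider points over $z_0+E$ of depth at most $s'$, where $s'\ge s$. Jensen's inequality for $\ell$ shows that their barycentres $\bar q$ satisfy
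$$D(\bar q)\lesssim s',\qquad\Big|y(\bar q)-\sum\beta_iy(q_i)\Big|\le\varepsilon s'.\tag{5.2}$$
The same holds for points on the geodesics joining them.

(i) Join $x$ and $\sigma(y(x))$ to $\sigma(2z_0-y(x))$. By (5.2) and (3.3), both midpoints are within $C(D(x)+s)$ of $\sigma(z_0)$. Apply Toponogov's theorem.

(ii) For convex weights, (5.2) and (i) give $d(x,\bar q)\lesssim s$. The function $\Phi$ is semiconcave and has zero differential at $\bar q$. Hence
$$\Big|\sum\beta_i\log_xq_i\Big|^2\lesssim\Phi(x,\beta)-\min\Phi\lesssim s^2.$$
In particular $\log_xq+\log_xq^-=O(s)$, where $q^-=\sigma(2y(x)-y(q))$. This reduces general weights to convex ones.

(iii) The functions $-\ell$ and $F-\lambda_F\cdot y-C\ell$ are semiconcave and oscillate by $O(s)$. So their derivatives along $\log_xq$ and $\log_xq^-$ are at least $-Cs$. By (ii), they are $O(s)$. The estimate for $y$ follows from that for $\ell$. ∎

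If $\Delta w_0(z_0,\cdot)\lesssim s$ on $E$, then every function (5.1) satisfies the hypothesis of (iii). Indeed, by (i) the maximizers of $h+cF$ lie in the tube, so $cF=(\mu_F-\mu)\circ y+O(s)$ there.

### 5.2. Flatness

The following is the central geometric estimate. It says that a single convex function controls the failure of the tubes to be Euclidean.

**Proposition 5.3.** *Let $t$ be small and let $S\subset S_t$ be $t$-separated. There is a convex function $w^{(t)}$ on the unit ball, with Lipschitz constant $\lessapprox1$, such that*
$$\kappa_{\sigma(z)}\big(\sigma(z+X),\sigma(z+X')\big)\lessapprox t^2$$
*whenever $z\in S$, $\ \Delta w^{(t)}(z,X)\le t$ and $\Delta w^{(t)}(z,X')\le t$.*

*Proof.* It suffices to find, for each $S'\subset S$, a function that works at half of the points of $S'$. We can then add $O(\log\frac1t)$ such functions.

By [B], there is a convex $1$-Lipschitz $w_1$ whose subdifferentials at the points of $S'$ divide the unit ball into parts of equal volume. Apply Lemma 2.2 to $w=w_0+w_1$, taking $P$ large. We show that the resulting $W$ works.

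For $z\in S'$, put $U_z=\{X:B(z+X,z)\le t\}$. Let $\kappa(z)$ be the supremum of the quantity in the statement over $X,X'\in U_z$ and all choices of logarithms. Let
$$\Lambda_z=\{\lambda:\ |(\lambda-\nabla W(z))\cdot X|\le t/2\ \text{ on }U_z\}.$$

Select a point of $S'$ with the largest $\kappa$, delete the points within $d_W$-distance $P^{10}t$ of it, and repeat. Let $S''$ be the set of selected points. By Lemma 2.2, the subgradients of $w_1$ at the points deleted with $z$ lie in a set of volume $\lessapprox|\Lambda_z|$. So the mean of $\kappa$ over $S'$ is $\lessapprox\sum_{S''}|\Lambda_z|\kappa(z)$. We must prove that
$$\sum_{z\in S''}|\Lambda_z|\,\kappa(z)\lessapprox t^2.\tag{5.3}$$

*Step 1: a finite configuration.* Put $H(z)=\min_{S''}d_W(z,\cdot)$. We choose labelled points $z_i$ of two kinds, each with an amplitude $\tau_i$.

- For each $z\in S''$, take a triple $z,\ z+X,\ z+X'$ that realizes at least half of $\kappa(z)$. Put $\tau_i=Ct$.
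- In $\{|z|\le\frac12,\ H\ge P^{10}t\}$, take a maximal set with $d_W(z_i,z_j)\ge P^{-5}\min(H(z_i),H(z_j))$. Put $\tau_i=P^{-5}H(z_i)$.

Let $\xi_i$ be independent random variables with a fixed smooth density, supported in $[-1,1]$ and positive on $[-\frac12,\frac12]$. Define
$$V(b)=\mathbb E\max_i(b_i+\tau_i\xi_i).$$
We evaluate $V$ and its derivatives at $b_i=\lambda\cdot z_i-W(z_i)$. These numbers equal $W^*(\lambda)-B(z_i,z_\lambda)$, where $\nabla W(z_\lambda)=\lambda$.

Fix a cut-off $\zeta$ equal to $1$ for $|\lambda|\le A/2$ and supported in $|\lambda|\le2A/3$. Then $|z_\lambda|\le\frac12$ on its support, and $\zeta=1$ on every $\Lambda_z$.

Call $i$ *active* if it attains the maximum with positive probability. Put $H_\lambda=H(z_\lambda)$. We claim that each active index satisfies
$$H_\lambda\lessapprox\tau_i\lessapprox H_\lambda,\qquad d_W(z_i,z_\lambda)\lessapprox H_\lambda.$$

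Suppose first that $H_\lambda\ge P^{10}t$. Some point of the second kind is within $P^{-5}H_\lambda$ of $z_\lambda$. Comparison with it gives, for active $i$,
$$d_W(z_i,z_\lambda)\le P^{-4}H(z_i)+3P^{-3}H_\lambda.$$
The quasi-triangle inequality then gives $H_\lambda/P\le H(z_i)\le PH_\lambda$. If instead $H_\lambda<P^{10}t$, compare with the nearest point of $S''$. This proves the claim.

By (2.4) and a volume count, the number of active indices is $\lessapprox1$.

*Step 2: the derivatives of $V$.* If $\Gamma_i$ is the distribution function of $\tau_i\xi_i$, then
$$V=\int\Big(1_{x>0}-\prod_i\Gamma_i(x-b_i)\Big)dx.$$
Put $T_{ijl}=\partial_i\partial_j\partial_lV$. We read off three facts.

- Derivatives of $V$ involve only active indices, and those of order $N$ are $\lessapprox H_\lambda^{1-N}$.
- $T_{ijl}\ge0$ for distinct indices.
- $\sum_iT_{ijl}=0$.

For $\lambda\in\Lambda_z$ we have $z_\lambda\in z+U_z$. Only the triple at $z$ is then active, and its values $b_i$ differ by $O(t)$. So $T_{ijl}\gtrsim t^{-2}$ for this triple.

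*Step 3: an identity.* Put $x_i=\sigma(z_i)$ and $X_{ij}=\log_{x_i}x_j$. Since $T$ sums to zero in each index,
$$\sum T_{ijl}\,\kappa_{x_i}(x_j,x_l)=-2\sum T_{ijl}\langle X_{ij},X_{il}\rangle.\tag{5.4}$$
On the left, the terms with a repeated index vanish. By (2.1), the others are bounded below by $-P^C$. So it suffices for (5.3) to show that the integral of (5.4) against $\zeta\,d\lambda$ is $\lessapprox1$.

Fix $i$, and consider all $j$ that are active together with $i$ for some $\lambda$. By Step 1 and Lemma 2.2, the points $z_j$ lie well inside an ellipsoid adapted to $(z,s)$, where $z\in S''$ and $s\lessapprox\tau_i$. Lemma 5.2(ii) therefore gives a linear map $L_i$ with
$$X_{ij}=L_i(z_j-z_i)+F_{ij},\qquad|L_i|\lessapprox1,\qquad|F_{ij}|\lessapprox\tau_i.$$
To define $L_i$, use the logarithms of points along the axes longer than $s$, and put it equal to zero on the other axes. If $s$ is not small, take $L_i=0$.

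Insert this into (5.4). The terms quadratic in $F$ are $\lessapprox1$ pointwise. In the other terms, the operator $\sum_j(z_j-z_i)\partial_j$ acts on derivatives of $V$ as $\nabla_\lambda$. After integration by parts, these terms become multiples of
$$\sum_{i,j}\int\partial_i\partial_jV\,\langle L_i\nabla\zeta,F_{ij}\rangle\,d\lambda\qquad\text{and}\qquad\sum_i\int\partial_iV\,\operatorname{tr}(L_i^TL_iD^2\zeta)\,d\lambda.$$
Both are $\lessapprox1$. ∎

## 6. Boxes

We choose, in this order, large constants $\Lambda\ll L$, a small upper bound $s_1$ for the scales, $c_0\ll s_1$, and finally $\delta$. The symbol $\varepsilon$ now also includes quantities that tend to $0$ with $s_1$. The symbol $o(1)$ denotes quantities that are small when $L$ is large and $\varepsilon$ is small, for fixed $\Lambda$. In this section, constants are independent of $\Lambda$ and $L$ unless we say otherwise.

Let $\eta=1/(40n)$. Apply Proposition 5.3 to a maximal $t$-separated subset of each $S_t$. Then apply Lemma 2.1 to the Lipschitz function
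$$w=w_0+\sum_{t\le s_1}t^\eta w^{(t)}.$$
Let $E(z,s)$ be obtained from $s^{5\eta}\Pi(z,s^{1-\eta})$ by increasing to $Ls$ all semiaxes shorter than $Ls$. Lemma 2.1 gives the following properties.

- $E(z',s)\approx E(z,s)$ for $z'$ in any fixed multiple of $E(z,s)$ about $z$.
- $E(z,2s)\subset CE(z,s)$, and $E(z,s)\subset C(s/s')^{5\eta}E(z,s')$ for $s\le s'$.
- The semiaxes satisfy $Ls\le a_m\le\dots\le a_1\le\varepsilon\sqrt s$.
- $\Delta w_0(z,\cdot)\le s$ and $\Delta w^{(s)}(z,\cdot)\le s$ on $s^{3\eta}\Pi(z,s^{1-\eta})$.

For each $s$ there is therefore a partition of unity $\theta_{s,i}$, subordinate to ellipsoids $z_i+E(z_i,s)$ of bounded overlap, with bounded derivatives in the norms of these ellipsoids [H, §1.4]. The *mass* of an ellipsoid is $\mathfrak m=\prod_js/a_j$. Since $\int\det D^2w_{s^{1-\eta}}\lesssim1$, we have
$$\sum_i\mathfrak m_{s,i}\lesssim\int\frac{s^m\,dz}{|E(z,s)|^2}\lesssim s^{-10m\eta}\le s^{-1/4}.\tag{6.1}$$

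A *box* of scale $s$ is a set
$$\{y\in z_0+CE(z_0,s),\ D\le Cs\},$$
where $z_0$ belongs to the chosen subset of $S_s$, and $C$ is any fixed constant. Let $a_je_j$ now denote the semiaxes of a much larger fixed multiple of $E(z_0,s)$. Put $b_j=(y-z_0)\cdot e_j/a_j$, so that $|b|$ is small on the box.

Fixed multiples of $E(z_0,s)$ are adapted, because $\mu$ is $\varepsilon$-Lipschitz. Horizontal lifting along the short axes shows that the functions (5.1) are affine in $y$ on the box, up to $O(Ls)$. For $f_j-Cv$ the error is $O(s)$, because its horizontal gradient is small.

We smooth the finitely many functions $\rho(\cdot,q)$ used below, and put
$$\rho_G(x,q)=e^{v(x)+v(q)}\rho(x,q)-(v(x)-v(q))^2.$$

**Proposition 6.1.** *On a box there are a smooth map $b'$ to $\mathbb R^m$ and a constant symmetric matrix $K_{ij}=a_ia_j(\delta_{ij}+o(1))$ with the following properties. For every constant form $J\approx I$,*
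$$\gamma=s^{-2}\big(G-K(db',db')\big)+\Lambda J(db',db')$$
*is a Riemannian metric with $G\lesssim a_1^2\gamma$. With respect to $\gamma$:*

*(i) The functions $\Lambda^{1/2}b'$ and $\ell/s$ are tame. The functions $a_j(b_j'-b_j)/s$ are $o(1)$, and so are their seminorms $[\cdot]$.*

*(ii) For $q$ in the box,*
$$\rho_G(\cdot,q)=\tfrac12K\big(b'-b'(q),\,b'-b'(q)\big)+s^2k_q,$$
*where $k_q$ is bounded and tame.*

*(iii) $u=\text{const}+\lambda_u\cdot y+su_1$, where $|\lambda_u|+|u_1|+[u_1]\le C_L(1+[u])$.*

*(iv) On the fibres of $y$, $\gamma=(1+o(1))s^{-2}G$. After a fixed magnification, $\gamma$ has an $(m,k,\delta'')$-structure at each point, with $\delta''$ as small as we wish when $\Lambda$ is large. Its map is $(\Lambda J)^{1/2}b$. On fibres, its functions equal $f_j/s$ up to constants.*

*Proof.* We first prove these statements for $g$ and $\rho$, in place of $G$ and $\rho_G$.

**Claim 1.** *There are points $q_{\pm j}$ in the tube, with $|y(q_{\pm j})-z_0\mp a_je_j|\le\varepsilon s$, such that $|\kappa_x(q,q_{\pm j})|\lesssim s^2$. Here $x$ is any point of the box, and $q$ is a point of the box or one of the $q_{\pm i}$.*

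Put $x_0=\sigma(z_0)$. For an axis that was not lengthened, let $q_{\pm j}$ be the point at fraction $s^\eta$ of a geodesic from $x_0$ to $\sigma(z_0\pm s^{-\eta}a_je_j)$. By Proposition 5.3 and (2.1), $\kappa_{x_0}\lesssim s^2$ for pairs of these points.

For the other axes we have $a_j\approx Ls$. There we let $q_{\pm j}$ be the endpoints of horizontal lifts from $x_0$. Let $q'$ be one of these endpoints, let $q^\pm=q_{\pm i}$ for any $i$, and put $F=d^2(\cdot,q^+)+d^2(\cdot,q^-)$. Then
$$\kappa_{x_0}(q^+,q')+\kappa_{x_0}(q^-,q')=F(x_0)-F(q')+2d^2(x_0,q')-2\langle\log_{x_0}q^++\log_{x_0}q^-,\log_{x_0}q'\rangle.$$
By Lemma 5.2, the last term is $O(s^2)$ and $F(x_0)\le\min F+Cs^2$. The same lemma gives
$$|\log_{q'}q^++\log_{q'}q^-|\ge2a_j-\varepsilon s.$$
Semiconcavity then gives $\min F\le F(q')-2a_j^2+Cs^2$. Since $d(x_0,q')\le a_j+\varepsilon s$, the right side of the identity is at most $Cs^2$.

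Now put $\beta_{\pm j}(b)=\frac1{2m}\pm\frac{b_j}2$. On the box these weights are bounded below. By (2.2), $\min\Phi(\cdot,\beta(b))\lesssim s^2$. By Lemma 5.2(ii), $\Phi(x,\beta(b(x)))\lesssim s^2$. So (2.1) and (2.2) bound $\kappa_x$ on all pairs of vertices.

Finally, let $q$ be in the box and put $\beta=\beta(b(q))$. Summing over the vertices $q_i$,
$$\sum\beta_i\kappa_x(q,q_i)=\Big|\log_xq-\sum\beta_i\log_xq_i\Big|^2+\tfrac12\sum\beta_i\beta_j\kappa_x(q_i,q_j)-2\Phi(q,\beta)\lesssim s^2.$$
With (2.1), this proves the claim.

**Claim 2.** *The map $b'$ can be defined by minimizing $\Phi$ in $b$.*

Write
$$\Phi(x,\beta(b))=\Phi(x,\beta(0))-b\cdot P(x)+\tfrac12K(b,b),$$
so that $\nabla P_j=\frac12(\log q_j-\log q_{-j})$. We have
$$\langle\log_xq,\log_xq'\rangle=\rho(x,q)+\rho(x,q')-\rho(q,q')-\tfrac12\kappa_x(q,q').$$
Claim 1 therefore gives
$$\begin{aligned}\langle\nabla P_i,\nabla P_j\rangle&=K_{ij}+O(s^2),\\ \langle\nabla_x\Phi(x,\beta(b)),\nabla P_j\rangle&=(P-Kb)_j+O(s^2),\\ \langle\nabla\rho(\cdot,q),\nabla P_j\rangle&=P_j-P_j(q)+O(s^2).\end{aligned}\tag{6.2}$$

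By Lemma 5.2(ii), $\nabla P_j=\log_x\sigma(y(x)+a_je_j)+O(s)$. Horizontal lifting bounds its length by $(1+\varepsilon)a_j+Cs$. By Lemma 5.2(iii), $dy(\nabla P_j)=a_je_j+O(\varepsilon s)$. So $\nabla P_j/a_j=\nabla(y\cdot e_j)+o(1)$, and $K$ has the stated form.

Put $b'=K^{-1}P$ and $\Psi=\Phi(\cdot,\beta(b'))$. At $b=b(x)$, the vector $\nabla_x\Phi$ has length $\lesssim s$ and horizontal part at most $\varepsilon s$. So (6.2) gives $a_j(b_j'-b_j)=o(s)$.

Let $g_V$ be the part of $g$ tangent to the fibres of $b'$. The first line of (6.2) gives
$$\gamma=s^{-2}g_V+(\Lambda J+O(1))(db',db').$$
Hence $g\lesssim a_1^2\gamma$, and
$$|dF|_\gamma\lesssim s|dF|_g+\Lambda^{-1/2}\sum_j|dF(\nabla P_j)|.$$
By (6.2) and Lemma 5.2, the functions $\Psi/s^2$, $k_q$ and $\ell/s$ have bounded gradients for $\gamma$. The same estimates give the gradient bounds in (i), (iii) and (iv).

The function $k_q$ is bounded. Indeed, $\log_xq$ is within $O(s)$ of the span of the $\nabla P_j$, and its products with them are given by (6.2).

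**Claim 3.** *The required bounds on Hessians and curvature hold.*

Put
$$\varpi=s^{-2}\sum_{\pm j}\big((1+Ca_1^2)g-\operatorname{Hess}^g\rho(\cdot,q_{\pm j})\big)\ge0.$$
Then $\pm\operatorname{Hess}^gP_j\le s^2\varpi$. Since $a_1^2g\lesssim s^2\gamma$, differentiation of $\Psi$ gives
$$\operatorname{Hess}^g(\Psi/s^2)\le C\gamma-c\varpi.$$

We have $s^2\gamma=g-K'(db',db')$, where $K'=K-\Lambda s^2J$ is constant. Therefore
$$\operatorname{Hess}^\gamma F=\operatorname{Hess}^gF+s^{-2}\langle dF,db'\rangle_\gamma\cdot K'K^{-1}\operatorname{Hess}^gP.$$
The last term is $O(\Lambda^{-1/2}|dF|_\gamma)\varpi$. For large $\Lambda$ it follows that
$$\varpi\lesssim\operatorname{Hess}^\gamma(-\Psi/s^2)+C\gamma.$$
So any error that is a small multiple of $\varpi$ can be absorbed in the function $v$ of a structure.

The Gauss equation gives
$$R_\gamma\ge-o(1)\,\gamma\wedge\gamma-C\Lambda^{-1}\varpi\wedge\varpi.$$
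We also have $g/s\le\varepsilon\gamma$, and
$$\pm\operatorname{Hess}^g(a_jb_j'/s)\lesssim\varpi/L,\qquad\pm\operatorname{Hess}^g(y_i/s)\le\varepsilon\big(\operatorname{Hess}^g(\ell/s)+\gamma\big).$$
The functions $k_q+C\Psi/s^2$ and $-\ell/s+C\Psi/s^2$ are semiconcave for $\gamma$.

Subtract their affine parts from the functions (5.1), and divide by $s$. The same bounds then control their Hessians. For the $f_j$, the resulting supergradients have almost unchanged vertical parts, and horizontal parts $O(\Lambda^{-1/2})$. This proves (i)–(iv) for $g$.

**Claim 4.** *The statements pass from $g$ to $G=e^{2v}g-2dv^2$.*

Put $y'=(a_jb_j')$, and use the inner product for which $|dy'|^2=K(db',db')$. Since $-v/\delta$ is one of the functions (5.1), we have
$$v=v_0+\lambda'\cdot y'+sv',$$
where $v_0$, $\lambda'$, $v'$ and $[v']$ are at most $\varepsilon$. Absorb the constant $e^{2v_0}$ in $K$. Let $\Delta$ denote the difference of values at $x$ and $q$, and put
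$$y''=y'+(\lambda'\cdot y')y'-\tfrac12|y'|^2\lambda'.$$
Since $a_1^2\le\varepsilon s$, the difference $e^{v(x)+v(q)}|\Delta y'|^2-|\Delta y''|^2$ is $\varepsilon s^2$ times a bounded tame function.

Write $v=v_0+\lambda'\cdot y''+sv''$ and $A=I-2\lambda'\otimes\lambda'$. Completing the square gives
$$|\Delta y''|^2-2(\Delta v)^2=A(\Delta y''',\Delta y''')+O(1)s^2(\Delta v'')^2,\qquad y'''=y''-2sv''A^{-1}\lambda'.$$
The same identities hold for differentials. Replace $y'$ by $y'''$, change $K$ accordingly, and apply Lemma 3.2. ∎

A box is covered by a bounded number of $\gamma$-balls of any fixed radius. To see this, lift along $b$ to finitely many fibres. Then use Lemma 5.2(i), Lemma 3.3(iii) and the doubling property of $g$.

## 7. Boundedness results II: the general case

We now complete the proof of Theorem 3.5. Put $\hat u=u+p\cdot y$ and $\mathcal N=e^{C[u]-|p|}$.

For $z\in\mathbb R^m$ and a scale $s$, define a signed measure $\nu_{z,s}$ as follows. Give the points $\sigma(z_i\pm a_je_j)$ the affine weights whose $y$-barycentre is $z$, and average over $i$ with the $\theta_{s,i}(z)$. A partition of unity in $\log r$ extends this to a smooth family $\nu_{z,r}$. It has total mass $1$, and $\int y\,d\nu_{z,r}=z$.

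In the same way, let $J(z,r)$ be a smooth average of the quadratic forms defining the ellipsoids $E(z_i,s)$.

Let $H(z)$ be the least scale $s$ such that $z\in z_0+E(z_0,s)$ for some $z_0\in S_s$. Put $\varrho=\max(D,H\circ y)$. By the properties of $E$, we have $H\lesssim s$ on $z+CE(z,s)$ whenever $H(z)\le s$. Each point with $\varrho\lesssim s$ lies well inside a box of scale $\approx s$.

**Claim 1.** *In the region $\varrho\le s_1/C$ there is a smooth function $r\approx\varrho$, such that $r/s$ is tame on the part $\{r\approx s\}$ of each box of scale $s$.*

Let $\theta_s$ be the sum of those $\theta_{s,i}$ whose support meets $\{H\le s\}$. With $\chi$ as in §4.2, put
$$\chi_s=\theta_s(y)\,\chi\Big(\frac{\int h\,d\nu_{y,s}-h}{Cs}\Big),\qquad r=\sum_{s\le s_1}s(1-\chi_s).$$
Then $\chi_s=1$ where $\varrho\le s$, and $\chi_s=0$ where $\varrho\ge Cs$. On a box of scale $\approx s$, $\chi_s$ is a bounded smooth function of $b$ and $\ell/s$. This proves the claim.

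We call $\{r\approx s\}$ the *regular part* of the box. By (3.4), its points are $cs$-improvable, unless $s\approx s_*$.

**Claim 2.** *There are a metric $\hat G$ on $\{(z,r):H(z)\lesssim r\}$, and a map $\hat Y=(Y,r)$, with the following properties on regular parts.*

*(a) $(Y-y)/s$ is $o(1)$, and so is its seminorm.*

*(b) Put*
$$G_1=G-\hat Y^*\hat G,\qquad G_0=G_1+\hat G_{\hat Y}\big((dY-dy,dr),(dY-dy,dr)\big).$$
*After a fixed magnification about any point, $s^{-2}G_0$ and $s^{-2}G_1$ are small perturbations of $\gamma$, in the sense of Lemma 3.2.*

*(c) $\hat G\approx dz^2+dr^2$. There are coordinates $(\bar b,r/s)$ in which $s^{-2}\hat G$ is the constant $s^{-2}K$ plus a bounded smooth tensor, and $s^{-2}\hat G\approx s^{-2}K\oplus1$. The constants here may depend on $\Lambda$.*

"Bounded smooth" includes bounds on derivatives.

Define $Y(x)$ as the critical point near $y(x)$ of the function
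$$z\mapsto\int\rho_G(x,\cdot)\,d\nu_{z,r(x)}-\tfrac12\iint\rho_G\,d\nu_{z,r(x)}\,d\nu_{z,r(x)}.$$
On a box, put $\bar b(z,r)=\int b'\,d\nu_{z,r}$. By Proposition 6.1(i), $a_j\bar b_j=(z-z_0)\cdot e_j+o(s)$, with derivatives in the normalized variables.

By Proposition 6.1(ii), the function above equals $\frac12K(b'(x)-\bar b,\,b'(x)-\bar b)$ plus $s^2$ times a bounded smooth function of the $k_q(x)$, $\bar b$ and $r/s$. We have $s^2K^{-1}=O(L^{-2})$. So the critical point exists, is unique, and satisfies
$$\bar b(\hat Y)=b'+s^2K^{-1}k,\tag{7.1}$$
where $k$ is bounded and tame. This gives (a).

Next let $\hat G^0$ be minus the mixed second derivative of $\iint\rho_G\,d\nu_{z,r}\,d\nu_{z',r'}$ on the diagonal. By Proposition 6.1(ii),
$$\hat G^0=K(d\bar b,d\bar b)+s^2T,$$
where $T$ is bounded and smooth, independently of $\Lambda$ and $L$. Put
$$\hat G^1(X,X)=\max_{dr(X')=0}\big\{2\hat G^0(X,X')-\hat G^0(X',X')-\Lambda r^2J(X',X')\big\},$$
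$$\hat G=\hat G^1+\Lambda^{-1}dr^2.$$
These definitions do not refer to a box. The form $\hat G^1$ is nonnegative and has rank $m$.

Let $S$ be the restriction of $T+\Lambda(r/s)^2J$ to $\{dr=0\}$, and put $X_b=d\bar b(X)$. Computing the maximum gives
$$\hat G^1(X,X)=K(X_b,X_b)-s^2S(X_b,X_b)+2s^2T(X,X_b)+s^4\,\big|SX_b-TX\big|^2_{(K+s^2S)^{-1}}.$$
This proves (c).

Take for the constant form in $\gamma$ the value of $(r/s)^2J$ at the point under consideration. By (7.1), $s^{-2}G_1-\gamma$ is a sum of the following terms:

- $\Lambda$ times the variation of $(r/s)^2J$, applied to $db'$;
- bounded multiples of products of $db'$ with differentials of tame functions;
- $-\Lambda^{-1}d(r/s)^2$;
- tame terms of size $o(1)$.

The first is small after magnification. The second has size $O(\Lambda^{-1/2})$, because $\Lambda^{1/2}b'$ is tame. So all four are small.

Finally, the $dr^2$ coefficient of $\hat G$ is $\Lambda^{-1}+o(1)$. With (a), this shows that $s^{-2}(G_0-G_1)$ is small as well. Claim 2 is proved.

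We now define the measures to be compared. Put
$$\varphi(z,r)=\int\hat u\,d\nu_{z,r},\qquad u'=\hat u-\varphi\circ\hat Y.$$
For a function $\alpha$ on $M$ with values in $[0,1]$, put
$$Y_\alpha=y+\alpha(Y-y),\qquad G_\alpha=\alpha G_1+(1-\alpha)G_0.$$
On $M\times\mathbb R^m\times\mathbb R$, with points $(x,\pi,\pi')$, consider two closed forms:

- $\Xi_\alpha$, the pull-back of $U_{G_\alpha}$ by the covector $d(\alpha u')-\pi\cdot dY_\alpha-\pi'\,d(\alpha r)$;
- $\Omega_\alpha$, the pull-back of $U_{\hat G}$ by the covector $d\varphi+(\alpha\pi,\pi')$ at the point $(Y_\alpha,r)$.

Let $\mathcal M_\alpha$ be the integral of $\Xi_\alpha\wedge\Omega_\alpha$ over $(\pi,\pi')$. It is a measure on $M$. The integral converges, because $\Omega_\alpha$ decays in $\pi'$ and $dY_\alpha$ has rank $m$.

**Claim 3.** *With suitable orientation conventions,*
$$\mathcal M_1=\mathfrak e_G(\hat u),\qquad\mathcal M_0=\mathfrak f\wedge(y,r)^*\Theta.$$
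*Here $\Theta$ is a closed $m$-form in $(z,r)$, and $\mathfrak f$ is a closed $(n-m)$-form. On each fibre of $y$, $\mathfrak f$ restricts to the Euler measure $\mathfrak e(0)$ of the metric induced by $G$.*

Let $Z_1$ and $\hat Z$ be independent Gaussian functions for $G_1$ and $\hat G$. Then $Z=Z_1+\hat Z\circ\hat Y$ is a Gaussian function for $G$. The equations
$$d(u'+Z_1)=(\pi,\pi')\cdot d\hat Y,\qquad d(\varphi+\hat Z)=-(\pi,\pi')$$
describe the critical points of $\hat u+Z$. Eliminating $(\pi,\pi')$ shows that their Jacobian is $\det\operatorname{Hess}(\hat u+Z)$. This proves the first formula.

For $\alpha=0$, the form $\Xi_0$ does not involve $\pi'$, and $\Omega_0$ does not involve $\pi$. Integrate them separately to obtain $\mathfrak f$ and $\Theta$. Integration in $\pi$ imposes criticality along the fibres of $y$, and on these fibres $G_0=G$. This proves the claim.

**Claim 4.** *Let $\alpha$ be tame, and let $\psi'$ be supported in the regular part of a box of mass $\mathfrak m$. Then*
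$$\Big|\int\psi'\,\mathcal M_\alpha\Big|\lesssim\mathfrak m\,\mathcal N\,\|\psi'\|_\gamma.$$

Cover the regular part by boundedly many small balls. On each, apply Proposition 6.1(iv), then Lemma 3.4, then Claim 2 and Lemma 3.2. We find that a magnification of $s^{-2}G_\alpha$ has an $(m,k+1,\delta')$-structure or an $(m+1,0,\delta')$-structure. Its first $m$ coordinates are affine in $Y_\alpha$.

Put $\tilde\pi_j=\pi_ja_j/s$, so that $|\pi|\le|\tilde\pi|/L$, and put $u_*=C_L(1+[u])$. By Proposition 6.1(iii) and Claim 2(a),
$$[\alpha u'/s]\lesssim u_*+|p|,\qquad d\varphi=(p,0)+O(u_*).$$

Write $U_{\hat G}$ in the coordinates of Claim 2(c). Its curvature and its Christoffel symbols of the first kind are bounded. Its factor $\det^{-1/2}$ is $\approx\mathfrak m$. In these coordinates, $\varphi/s$ is an affine function plus a smooth function of size $O(u_*+|p|)$.

Thus $\Omega_\alpha$ is a sum of products of $d\tilde\pi$, $d\pi'$ and differentials of tame functions. The Lipschitz norms of its coefficients are at most $\mathfrak m$, times a polynomial in $u_*,p,\tilde\pi,\pi'$, times
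$$\exp\Big(-c\big(|p|-|\tilde\pi|/L-u_*\big)_+^2-c\big(|\pi'|-u_*\big)_+^2\Big).$$

For fixed $(\tilde\pi,\pi')$, the product with $\Xi_\alpha$ is therefore a combination of minor measures. By the inductive hypothesis, these are bounded by a multiple of
$$\exp\big(C_1(u_*+|p|+|\pi'|)-c\Lambda^{-1/2}|\tilde\pi|\big),$$
where $C_1$ does not depend on $L$.

Now use $e^{-cx_+^2}\lesssim e^{-(C_1+2)x}$. If $L$ is large, the product of the two bounds is integrable in $(\tilde\pi,\pi')$, with integral $\lesssim\mathfrak m\mathcal N$. This proves the claim.

The same computation shows that, in the variables $(b,r/s)$, the coefficients of $\Theta$ and their first derivatives are $\lesssim\mathfrak m\mathcal N$.

**Claim 5.** $\ \big|\int\psi\,(\mathcal M_1-\mathcal M_0)\big|\lesssim\mathcal N\|\psi\|$.

Take a dyadic partition of unity $\vartheta(r/s)$. Consider those functions $\theta_{s,i}(y)\vartheta(r/s)$ whose supports meet $\operatorname{supp}\psi$. There are finitely many, since $r\gtrsim s_*$. Order them, and let $\alpha_l$ be the partial sums. By bounded overlap, each $\alpha_l$ is tame on regular parts. The last one equals $1$ on $\operatorname{supp}\psi$.

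The difference $\mathcal M_{\alpha_l}-\mathcal M_{\alpha_{l-1}}$ has compact support in the regular part of a single box. By §2.2 and Stokes' theorem, its total integral is zero. So we may subtract from $\psi$ its value at a point of the box.

After multiplication by a cut-off, the resulting function has $\gamma$-norm $\lesssim a_1\|\psi\|\le\sqrt s\,\|\psi\|$. By Claim 4 and (6.1), the sum of all these differences is at most
$$C\mathcal N\|\psi\|\sum_s\sqrt s\sum_i\mathfrak m_{s,i}\lesssim\mathcal N\|\psi\|\sum_ss^{1/4}\lesssim\mathcal N\|\psi\|.$$

**Claim 6.** $\ \big|\int\psi\,\mathcal M_0\big|\lesssim\mathcal N\|\psi\|$.

Let $r_s$ be a smooth version of $\max(r,s)$, equal to $s$ for $r\le s/2$ and to $r$ for $r\ge2s$. For very small $s$ we have $r_s=r$. For some $s_0\approx c_0$ we have $r_{s_0}=s_0$ on $\operatorname{supp}\psi$.

In the measure $\mathfrak f\wedge(y,r_s)^*\Theta$, pass from $r_s$ to $r_{2s}$ through the functions
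$$r_s+\alpha(y)(r_{2s}-r_s),$$
where $\alpha$ runs over the partial sums of the $\theta_{s,i}$. We keep only those $i$ that affect $\operatorname{supp}\psi$.

Each step changes the measure only on a compact subset of one box. It preserves the total integral, because $\mathfrak f$ and $\Theta$ are closed. So again we may subtract a constant from $\psi$. The change is a sum of terms of two types.

The terms containing $dr$ are supported in the regular part. They are integrals in $\tilde\pi$ of minor measures for $G_0$, and are estimated as in Claim 4.

The remaining term is $F\,\mathfrak f\wedge db_1\wedge\dots\wedge db_m$. On each fibre, $F$ has support of diameter $\lesssim s$, and $|F|+s\operatorname{Lip}F\lesssim\mathfrak m\mathcal N$. Integrate first along the fibres. By Claim 3 and Lemma 3.3(ii), the inductive hypothesis for $(n-m,0,0)$ applies to them at scale $s$.

Thus each step contributes $\lesssim\sqrt s\,\mathfrak m\mathcal N\|\psi\|$, and (6.1) bounds the sum. At the end we are left with $\int\psi\,\mathfrak f\wedge(y,s_0)^*\Theta$. Since $s_0$ is a constant, the estimate on fibres bounds this too.

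Claims 3, 5 and 6 give (3.1). The proof of Theorem 3.5 is complete. ∎

## 8. Intrinsic volumes

*Proof of Theorem 1.2.* Consider $\mathbb R\times M$ with the metric $G=d\tau^2+e^{2\tau}g$, and the function $u=\tau^2/2$. For bounded $\tau$, the curvature of $G$ is bounded below and $[u]$ is bounded. So a fixed magnification has $(0,0,\delta)$-structures with $v=0$.

By Theorem 3.5 and a partition of unity,
$$\Big|\int\phi(\tau)\psi(x)\,\mathfrak e_G(u)\Big|\le C(n,\phi)\|\psi\|$$
for every smooth $\phi$ supported in $[-1,1]$.

In an orthonormal frame, the curvature of $G$ is $e^{-2\tau}R_M-G\wedge G$. The Hessian of $u$ equals $1$ along $\partial_\tau$ and $\tau$ times the identity along $M$. Expanding the Euler measure, we obtain
$$\mathfrak e_G(u)=e^{-\tau^2/2}\sum_{n-k\ \mathrm{even}}e^{k\tau}p_k(\tau)\,\lambda_k(x)\,d\tau\,d\mathrm{vol}.$$
Here $p_k$ is a universal polynomial of degree exactly $k$. Its leading term is the one that uses only the Hessian of $u$, apart from the factors $R_M$.

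The functions $e^{k\tau}p_k(\tau)$ are linearly independent on $[-1,1]$. We can therefore choose $\phi$ so as to isolate any given $\lambda_k$. ∎

*Proof of Theorem 1.3.* Let $0<r\le1$, and suppose that $M$ is covered by $N$ balls of radius $r$. Apply Theorem 1.2 to the metric $r^{-2}g$, with a partition of unity of bounded Lipschitz norms. We obtain
$$|V_k(M)|\le C(n)\,N\,r^k.$$
For $r=1$, the Bishop–Gromov inequality bounds $N$ in terms of $n$ and $D$. This proves the first assertion.

Suppose now that $M_i$ converges to an Alexandrov space $X$ of dimension $l<k$. For fixed $r$ and large $i$, we can take $N\le C(X)r^{-l}$. Hence
$$\limsup_i|V_k(M_i)|\le Cr^{k-l},$$
and we let $r\to0$. ∎
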